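\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Res}{Res}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\rddown}[1]{\left\lfloor{#1}\right\rfloor}

\title{A small bound for anticanonical volumes of Fano 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every Fano 4-fold with canonical singularities has anticanonical volume less than $28951$. The largest known value is $3528$.
\end{abstract}
\maketitle

\section{Introduction}

The ground field is $\C$. By the Lefschetz principle, the theorems hold over any algebraically closed field of characteristic zero.

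Fano varieties of fixed dimension with canonical singularities form a bounded family \cite{BAB}, and one would like to know how large their anticanonical volume can be. In dimension 3, Jiang--Zou \cite{JZ} proved the bound $324$ and Jiang--Zhang--Zou \cite{JZZ} proved the optimal bound $72$.

In dimension 4 the expected answer is $3528$, the volume of $\PP(1,1,12,28,42)$. Balletti--Kasprzyk--Nill \cite{BKN} confirmed this for toric varieties, and Bie--Yu \cite{BY} for $\Q$-factorial Gorenstein varieties of Picard number one. For arbitrary canonical Fano 4-folds, Birkar \cite{B4} found an explicit bound, which exceeds $10^{1900}$. The bounds of Bie--Du--Yu \cite{BDY} for $\epsilon$-lc Fano varieties are polynomial in $1/\epsilon$, but their constant is not explicit in dimension 4.

We prove a bound within a factor of $8.21$ of the expected one.

\begin{thm}\label{t-4d}
Let $X$ be a projective 4-fold with canonical singularities such that $-K_X$ is nef and big. Then
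$$
(-K_X)^4\le \frac{72\cdot 396^2}{390}<28951.
$$
\end{thm}

Nothing is assumed about the Gorenstein index, the Picard number or $\Q$-factoriality. The number $396$ comes from an estimate in dimension 3, which also gives the following.

\begin{thm}\label{t-3d}
Let $X$ be a projective 3-fold with canonical singularities such that $-K_X$ is nef and big. Then $(X,\frac{1}{396}D)$ is lc for every $0\le D\sim_\Q -K_X$.
\end{thm}

We do not reach $3528$. Our bound is the value of $72m^2/(m-6)$ at $m=396$, and the value at $m=42$ is exactly $3528$. To obtain the optimal bound by this method, one would have to replace $396$ by $42$ in Proposition \ref{p-ratio}, and also sharpen the estimate in Step 3 of the proof of Theorem \ref{t-4d}.

As in \cite{B4}, we reduce to bounding the coefficient of a divisor on a Fano variety of smaller dimension. We do this along a pencil, so the final bound is roughly linear in that coefficient rather than quartic. Bounding volumes by thresholds on fibres is the method of \cite{Jvol,JZ}. We combine it with the basis type divisors of \cite{FO}, which were applied to families in \cite{CoP}. The pencil comes from the Harder--Narasimhan filtration of the tangent sheaf, through a variant of the jet estimate of \cite[Section 3]{BY}; this approach goes back to Ran--Clemens \cite{RC}.

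In $396=6\cdot 66$, the factor $66$ is the bound of Jiang--Liu \cite{JL} on Fano indices. The factor $6$ comes from Lemma \ref{l-local}, which takes the place of the gap $\frac1{13}$ of \cite{Jgap,LX} used in \cite{B4}. Its proof uses weights on hyperquotient singularities, in the manner of \cite{Reid,Jgap}.

\section{Proof of results}

We follow \cite{KM}, except that $a(G,X,B)$ denotes the log discrepancy. Divisors have rational coefficients. For $c\ge0$ we say that $(F,-cE)$ is \emph{canonical} if all its log discrepancies are at least $1$. A semi-ample divisor $L$ occurring in a boundary stands for $\frac1mH$, where $H\in|mL|$ is general and $m$ is large and divisible. We write $\Theta\wedge 1$ for the divisor obtained by lowering the coefficients of $\Theta$ that exceed $1$ to $1$. We use the MMP and the extraction of divisors as in \cite{BCHM}. Put
$$
m_1=2,\qquad m_2=6,\qquad m_3=396.
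$$

We need the following results.

\smallskip
(A) \cite[Theorem 1.1]{JL}. If $V$ is a canonical Fano 3-fold and $-K_V\sim_\Q tG$ with $G$ an integral Weil divisor, then $t\le 66$. This also holds when $\dim V\le 2$, since then $K_V$ is Cartier and $t\le \vol(-K_V)\le 9$.

\smallskip
(B) \cite{GKP}. Let $X$ be normal, projective and $\Q$-factorial, and let $\gamma$ be a movable curve class. Torsion free sheaves have Harder--Narasimhan (HN) filtrations with respect to $\gamma$, and reflexive tensor products of semistable sheaves are semistable.

The \emph{slopes} $b_1\ge\dots\ge b_n$ of a sheaf of rank $n$ are those of its HN factors, repeated according to rank. Recall that $b$ is \emph{majorised} by a non-increasing sequence $b'$ if the two have the same sum and each partial sum of $b$ is at most that of $b'$. If moreover $b'$ is positive, then so is $b$, and $\prod b_i\ge\prod b_i'$. The slopes of a sheaf are majorised by the collected slopes of the factors of any filtration with torsion free factors.

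\smallskip
(C) \cite[Theorem 1.1]{CP}. A foliation whose slopes are all positive is algebraically integrable. On $X$ as in (B), one applies this on a resolution to the pullback of $\gamma$.

Let $\Delta$ be a reduced divisor and let $\mathcal G$ be a term of the HN filtration of $T_X(-\log\Delta)$ with positive slopes. By (B), the map $\wedge^2\mathcal G\to T_X(-\log\Delta)/\mathcal G$ given by the Lie bracket vanishes. So the saturation of $\mathcal G$ in $T_X$ is an algebraically integrable foliation.

\smallskip
(D) \cite[Theorem 3.4]{CP}. Let $\cF$ be the foliation given by a fibration of smooth projective varieties with general fibre $Z$, and let $B$ be a boundary with snc support. If $K_Z+B|_Z$ is pseudo-effective, then so is $K_\cF+B$.

\smallskip
(E) \cite[Corollary 3.6]{BJ}. Let $L$ be a big divisor on a smooth projective variety $Z$. For a prime divisor $E$ over $Z$ put
$$
S(E)=\frac1{\vol(L)}\int_0^\infty\vol(L-xE)\,dx,\qquad
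S_m(E)=\max\frac{\sum_i\ord_E s_i}{m\,h^0(mL)},
$$
where the maximum is over all bases $(s_i)$ of $H^0(mL)$. Then $S_m(E)\to S(E)$. Moreover, given $\epsilon>0$, for large divisible $m$ we have $S_m(E)\le(1+\epsilon)S(E)$ for all $E$ simultaneously.

\begin{lem}\label{l-local}
Let $(F,E)$ be a plt pair of dimension 3, where $E$ is a $\Q$-Cartier prime divisor. Assume that $(F,-cE)$ is canonical for some $c\ge0$. Call a prime divisor $G$ over $F$ \emph{critical} if $a(G,F,-cE)=1$ and $\ord_GE>0$, and in that case put
$$
\theta(G)=(1+c)\ord_GE=1-a(G,F,E).
$$
If there is a critical divisor, then there is one with $\theta(G)\ge\frac16$.
\end{lem}
\begin{proof}
\emph{Step 1.}
We begin by choosing coordinates. Fix a log resolution $Y\to F$, and let the $G_i$ be its exceptional divisors together with the birational transform of $E$. The pullback of $K_F-cE$ is $K_Y-R$ with $R\ge0$, so every critical divisor is one of the $G_i$. Take a critical $G$ with $\theta:=\theta(G)$ maximal, and assume that $\theta<\frac16$.

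We work analytically near a point of the centre of $G$. Let $\tilde F\to F$ be a Galois cover of germs, \'etale in codimension one, on which $K_F$ and $E$ become Cartier. The preimage $\tilde E$ of $E$ is a Gorenstein klt surface, so it is smooth or Du Val. Let $\tilde G$ be a divisor over $\tilde F$ lying above $G$, with ramification index $r$. Let $g$ generate its inertia group, and put $w=\frac1r\ord_{\tilde G}$. For a suitable primitive $r$-th root of unity $\zeta$, each $g$-eigenfunction $f$ has eigenvalue $\zeta^{rw(f)}$.

Write $\tilde F=(\phi=0)\subset\C^4$, where $\phi$ and the coordinates $x,y,z,e$ are $g$-eigenfunctions and $\tilde E=(e=0)$. If $\tilde E$ is smooth we take $\phi=xy-z$. By the equivariant splitting lemma and the classification of Du Val singularities, we can assume that one of the following holds:
\begin{itemize}
\item $\phi=xy+\psi(z,e)$;
\item $\phi=x^2+\psi(y,z,e)$, where $y^2$ occurs in $\psi$ and $x,y$ have opposite eigenvalues;
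\item $\phi=x^2+\psi(y,z,e)$, where $y^2z$ occurs in $\psi$;
\item $\phi=x^2+\psi(y,z,e)$, where $y^3$ and one of $z^3,z^4,yz^3,z^5$ occur in $\psi$.
\end{itemize}
Write $w_x=w(x)$, and so on. Thus $w_e=\theta/(1+c)$. All monomials of $\phi$ have the same weight $w_\phi$ modulo $\Z$. The form
$$
\omega=\Res\frac{dx\wedge dy\wedge dz\wedge de}{e\,\phi}
$$
generates $\cO(K_{\tilde F}+\tilde E)$. Its eigenvalue is $\zeta^{1+\ord_{\tilde G}\omega}$, and $1+\ord_{\tilde G}\omega=r(1-\theta)$. Therefore
\begin{equation}\label{e-cong}
w_x+w_y+w_z-w_\phi\equiv-\theta \pmod \Z.
\end{equation}

\emph{Step 2.}
Here we turn the maximality of $\theta$ into an inequality. Let $k\in\{2,3\}$ and consider the weights
$$
u_x=\{kw_x\},\quad u_y=\{kw_y\},\quad u_z=\{kw_z\},\quad u_e=kw_e,
$$
where braces denote fractional parts. Let $u(\phi)$ be the least $u$-weight of a monomial of $\phi$. We claim that
\begin{equation}\label{e-claim}
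\sigma:=u_x+u_y+u_z-u(\phi)>1.
\end{equation}

Suppose not. Then $\sigma\le1-k\theta$ by \eqref{e-cong}. The expression
$$
\Phi=s^{-u(\phi)}\phi(s^{u_x}x',s^{u_y}y',s^{u_z}z',s^{u_e}e')
$$
is a convergent power series in $x',y',z',e',s$. It vanishes at the origin and is not divisible by $s$. Where $s\ne0$, the hypersurface $W=(\Phi=0)$ is locally isomorphic to $\tilde F\times\C^*$, so $W$ is reduced. Since $g$-invariant monomials have integral $u$-weight, the substitution defines a map $W\to\tilde F/\langle g\rangle\to F$. We have
$$
\omega\wedge\frac{ds}{s}=\frac{s^{\sigma-1}}{e'}\,\omega_W,
$$
where $\omega_W$ generates the dualising sheaf of $W$. Both sides become single valued after taking a tensor power.

Let $P$ be a component of $(s=0)$ on the normalisation of $W$. Put $m=\ord_Ps$ and $n=\ord_Pe'$. The conductor is effective, so $\ord_P\omega_W\le0$. Near a general point of $P$ the map to $F$ lifts to $Y$. Let $n_i\in\Z_{\ge0}$ be the order along $P$ of the pullback of $G_i$. Logarithmic forms pull back to logarithmic forms, hence
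$$
0\le\sum n_i\,a(G_i,F,E)\le 1+\ord_P\Big(\omega\wedge\frac{ds}s\Big)\le 1-mk\theta-n.
$$
So $n=0$, and then $\sum n_i\ord_{G_i}E=mkw_e>0$. It follows that
$$
\sum n_i\,a(G_i,F,-cE)\le 1-mk\theta+(1+c)mkw_e=1.
$$
As $(F,-cE)$ is canonical, exactly one $n_i$ is nonzero, it equals $1$, and $G_i$ is critical. But then $\theta(G_i)=mk\theta>\theta$. This contradiction proves \eqref{e-claim}.

\smallskip
\emph{Step 3.}
Next we exclude $\phi=xy+\psi(z,e)$. By \eqref{e-cong}, $w_z\ge1-\theta$ and $u_z=1-k\theta$. Since $u(\phi)\ge0$ is congruent to $u_x+u_y$, \eqref{e-claim} forces $u(\phi)=u_x+u_y-1\in[0,1)$. In particular
\begin{equation}\label{e-carry}
\{kw_x\}+\{kw_y\}\ge1\qquad(k=2,3).
\end{equation}
For $k=2$, a monomial of $\psi$ of $u$-weight less than $1$ is either $e^l$ with $lw_e<\frac12$, or $ze^l$ with $lw_e<\theta$. In either case take $l$ minimal.

In the first case $w_x+w_y=w(\psi)=lw_e<\frac12$, contrary to \eqref{e-carry}.

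In the second case $w(\partial\psi/\partial z)=lw_e$. From
$$
\omega=\pm\frac{xy}{\partial\psi/\partial z}\cdot\frac{dx}x\wedge\frac{dy}y\wedge\frac{de}e
$$
we get $w_x+w_y\le1-\theta+lw_e<1$. The first two numbers are both congruent to $w_\phi$, so they are equal. Hence $\frac56<w_x+w_y<1$. Now \eqref{e-carry} says that $\rddown{kw_x}+\rddown{kw_y}\le k-2$ for $k=2,3$. So $w_x$ and $w_y$ are both less than $\frac12$, and one of them is less than $\frac13$. This is a contradiction.

\smallskip
\emph{Step 4.}
It remains to exclude $\phi=x^2+\psi(y,z,e)$. Take $k=2$ and put $\delta=2\theta<\frac13$. By \eqref{e-cong},
$$
\beta:=u_y+u_z-u_x\in\{-\delta,\ 1-\delta,\ 2-\delta\}.
$$
Also $u(\phi)$ equals $2u_x$ or $2u_x-1$, and accordingly $\sigma$ equals $\beta$ or $\beta+1$.

Consider a monomial of $\psi$ such that $\{w_v\}<\frac12$ for each $v\in\{y,z\}$ occurring in it. Its $u$-weight is twice a non-negative number congruent to $w_\phi$, so it is at least $2\{w_\phi\}=2u_x$. Thus \eqref{e-claim} implies that either $\beta=2-\delta$, or
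\begin{equation}\label{e-alt}
\beta=1-\delta,\ \text{ and some $v\in\{y,z\}$ has $\{w_v\}\ge\tfrac12$ and $u_v\le2u_x-1$.}
\end{equation}
We show that neither can happen.

In the case of $y^2$, we have $u_y=u_x>2u_x-1$, $\{w_z\}=\frac12-\theta$ and $\beta=1-\delta$. So both alternatives fail.

In the case of $y^2z$, we have $u_z=1-2\delta$ and $u_y=\{u_x+\delta\}$. If $u_x+\delta\ge1$, then $\beta=-\delta$. Otherwise $\beta=1-\delta$ and $2u_x-1<\min\{u_y,u_z\}$. Again both alternatives fail.

In the case of $y^3$, put $\rho=\{2w_x-2w_y\}$. Then
$$
u_x=\{3\rho\},\qquad u_y=\{2\rho\},\qquad u_z=\{\rho-\delta\}.
$$
So $\beta=1-\delta$ for $\rho$ in $[0,\delta)$, $[\frac13,\frac12)$ or $[\frac23,1)$, and $\beta=-\delta$ otherwise. On these three intervals $2u_x-1$ equals $6\rho-1$, $6\rho-3$ and $6\rho-5$ respectively. Hence \eqref{e-alt} requires
$$
\text{(i)}\ \ \tfrac14\le\rho<\delta,\qquad\text{or}\qquad
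\text{(ii)}\ \ \rho\ge1-\tfrac\delta5\ \text{ and }\ \{w_z\}\ge\tfrac12.
$$
According as $z^3$, $z^4$, $yz^3$ or $z^5$ occurs in $\psi$, \eqref{e-cong} gives
$$
\rho\in\{\tfrac13-\delta,\tfrac23-\delta,1-\delta\},\qquad
\rho=1-2\delta,\qquad \rho=1-3\delta,\qquad\text{or}\qquad \rho=\{-5\delta\}.
$$
When $\frac14<\delta<\frac13$, none of these lies in $[\frac14,\frac13)$, so (i) fails. The inequality $\rho\ge1-\frac\delta5$ can hold only for $z^5$ with $\delta>\frac15$. In that case $\{w_z\}=1-6\theta<\frac12$, so (ii) fails too.
\end{proof}

\begin{prop}\label{p-ratio}
Let $(F,E)$ be a projective plt pair of dimension $k\in\{1,2,3\}$, where $E$ is an ample prime divisor and $-K_F\sim_\Q qE$ with $q>1$. If $(F,-cE)$ is canonical for a rational number $c\ge0$, then
$$
\frac{q+c}{1+c}\le m_k.
$$
\end{prop}

If $E$ is only assumed reduced, it is automatically prime. Indeed, for $k\ge2$ it is normal and connected, and for $k=1$ it has degree less than $2$.

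\begin{proof}
The case $k=1$ is clear. Put $T=q+c$ and $\tau=(1+c)/T<1$.

\smallskip
\emph{Step 1.}
We treat $k=2$ by passing to a cone. Increasing $c$ slightly, we can assume that $a(G,F,-cE)>1$ whenever $\ord_GE>0$. Let
$$
C=\operatorname{Spec}\bigoplus_{m\ge0}H^0(\rddown{mTE})\,t^m.
$$
The zero set of $t$ is a prime divisor $E_C$, and its complement is $(F\setminus E)\times\C^*$. Let $\Omega$ be a formal root of a rational pluricanonical form on $F$ with $\Div\Omega=-qE$. Then $\Div(\Omega\wedge dt)=c'E_C$ for some $c'$.

A $\C^*$-invariant divisorial valuation over $C$ has the form $ft^m\mapsto w(f)+mn$. Here $w$ is a non-negative integer multiple of a divisorial valuation of $F$, and $n$ is an integer with $n':=n-Tw(E)\ge0$. Its log discrepancies with respect to $-\Div(\Omega\wedge dt)$ and $-\Div(t^{-\tau}\Omega\wedge dt)$ are
$$
a(w,F,-cE)+n'\qquad\text{and}\qquad a(w,F,E)+(1-\tau)n'.
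$$
The first is at least $1$. The second is non-negative and vanishes exactly for $E_C$. Using an equivariant log resolution, we see that $c'\ge0$, that $(C,-c'E_C)$ is canonical, and that $(C,E_C)$ is plt. The only critical divisor is $(w,n)=(0,1)$, and it has $\theta=\tau$. So $\tau\ge\frac16$ by Lemma \ref{l-local}.

\smallskip
\emph{Step 2.}
Suppose there is a counterexample with $k=3$ and $c=c_0$. We first make it extremal. Consider all triples $(F,E,c)$ satisfying the hypotheses, with $c\le c_0$. Each such $F$ is $\frac1{1+c_0}$-lc, because $(F,E)$ is lc and $(F,-cE)$ is canonical. So these $F$ are bounded \cite{BAB}. Computing degrees with respect to a bounded very ample divisor shows that $q$ takes only finitely many values.

Choose a triple with $q$ maximal, and then take $c$ minimal for this $(F,E)$. Still $1/\tau>396$, so $\dim F=3$. By (A), $c>0$. Minimality of $c$ then gives a critical divisor, and by Lemma \ref{l-local} there is one, say $G$, with
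$$
t:=T\ord_GE=\theta(G)/\tau>66.
$$

\smallskip
\emph{Step 3.}
Now we pass to a model on which $G$ is ample. Since $a(G,F,0)<1$, there is a $\Q$-factorial $F_1\to F$ extracting exactly $G$. The variety $F_1$ is of Fano type and $-K_{F_1}\sim_\Q qE+tG$. Run an MMP on $-G$. It ends with a Mori fibre space on whose general fibre $F'$ the restriction $G'$ of $G$ is ample. Let $E'$ be the restriction to $F'$ of the pushdown of $E$.

Let $H\sim_\Q E$ be general. Both $K_F+E+(q-1)H$ and $K_F-cE+TH$ are $\Q$-linearly trivial, so their log discrepancies are preserved. The first defines a plt pair on $F_1$. For the second, $G$ has coefficient $0$, and every divisor other than the support of $H$ has log discrepancy at least $1$. The support of $H$ is not contracted. Therefore $(F',E')$ is plt and $(F',-cE')$ is canonical.

We have $-K_{F'}\sim_\Q qE'+tG'$. If $E'\ne0$, then $E'$ is proportional to $G'$, so $-K_{F'}\sim_\Q q'E'$ with $q'>q$. This contradicts the choice of $q$. If $E'=0$, then $F'$ is a canonical Fano variety with $-K_{F'}\sim_\Q tG'$, which contradicts (A).
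\end{proof}

We will apply Proposition \ref{p-ratio} to data $(Z,L,B,\eta)$ satisfying the following conditions, which we call $(*)$:
\begin{itemize}
\item $Z$ is smooth and projective of dimension $k\in\{1,2,3\}$;
\item $L$ is semi-ample and big, and $K_Z+L$ is pseudo-effective;
\item $B$ is a boundary with snc support, and $\eta\in(0,1)$ is rational;
\item $K_Z+B+(1-\eta)L$ is not pseudo-effective, but becomes so after adding a multiple of $\rddown B$.
\end{itemize}
An MMP on $K_Z+B+(1-\eta)L$ then ends with a Mori fibre space. We write $F$ for its general fibre, and $L_F,B_F$ for the divisors induced on $F$. By the negativity lemma, the pullback of $L_F$ dominates that of $L$ on a resolution $\pi\colon Y\to F$ mapping to $Z$. So $K_Y+\pi^*L_F$ is pseudo-effective on every resolution of $F$.

\begin{prop}\label{p-mmp}
Assume $(*)$. Then there are a component $E$ of $\rddown{B_F}$ and numbers $T,\tau$ such that
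$$
L_F\sim_\Q TE,\qquad K_F+E+(1-\tau)L_F\sim_\Q0,\qquad \frac1{m_{\dim F}}\le\tau<\eta.
$$
In particular, $\eta>1/m_k$.
\end{prop}
\begin{proof}
By the last condition in $(*)$, some component of $\rddown B$ is horizontal on the Mori fibre space. Let $E$ be its restriction to $F$. Then $E$ is ample and $(F,E)$ is plt. The divisors $K_F,E,L_F$ are proportional, which defines $T$ and $\tau$. Since $K_F+B_F+(1-\eta)L_F$ is anti-ample, $\tau<\eta$; in particular $E$ is prime. Also $K_F+L_F\sim_\Q(\tau T-1)E$ is pseudo-effective, so $\tau T\ge1$.

Fix a rational number $c>\tau T-1$. Let $F_1\to F$ be a $\Q$-factorial terminal model extracting the divisors of log discrepancy at most $1$. Let $L_1$ be the pullback of $L_F$ and $E_1$ the birational transform of $E$. Then $F_1$ is of Fano type, and $K_{F_1}-cE_1+L_1$ is not pseudo-effective. Run an MMP on this divisor. Let $F'$ be a general fibre of the resulting Mori fibre space, with induced divisors $E'$ and $L'$. Since $K_{F_1}+L_1$ is pseudo-effective, $E'$ is ample.

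The MMP does not decrease the log discrepancies of $(F_1,-cE_1+L_1)$, so $(F',-cE')$ is canonical. The plt pair $(F,E+(1-\tau)L_F)$ has trivial log canonical class, and its crepant pullback to $F_1$ has effective boundary. So $(F',E')$ is plt and $-K_{F'}\sim_\Q qE'$ with $q>1$.

Finally, $K_{F'}-cE'+L'$ is anti-ample, while $L'-TE'$ is $\Q$-linearly equivalent to an effective divisor. Hence $q+c>T$. Proposition \ref{p-ratio} gives $T/(1+c)<m_{\dim F}$. Now let $c$ tend to $\tau T-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-3d}]
Let $\pi\colon Z\to X$ be a log resolution of $(X,D)$. Put $L=-\pi^*K_X$, so that $K_Z+L=R\ge0$ is exceptional. Put $\eta=\frac1{396}$, $\Theta=\eta\pi^*D$ and $B=\Theta\wedge1$. Then
$$
K_Z+B+(1-\eta)L\sim_\Q R-(\Theta-B),
$$
and $\Theta-B$ is supported on $\rddown B$. By Proposition \ref{p-mmp}, $(*)$ cannot hold, so this divisor is pseudo-effective. By log abundance in dimension 3 \cite{KMM}, it is $\Q$-linearly equivalent to an effective divisor. Since $R$ is the only effective divisor in its class, we get $\Theta-B\le R$. So the coefficients of $\Theta-R$ are at most $1$, which means that $(X,\eta D)$ is lc.
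\end{proof}

For the 4-fold theorem we also need the volume of $F$. The next lemma is a logarithmic version, for movable classes, of the estimate in \cite[Section 3]{BY}.

\begin{lem}\label{l-jets}
Let $X$ be a normal $\Q$-factorial projective variety of dimension $n$, let $L$ be big, and let $\gamma$ be a movable class with $L\cdot\gamma=1$. Let $E$ be zero or a prime divisor. If the slopes $b_i$ of $T_X(-\log E)$ are positive, then
$$
\frac n{n+1}\big(b_1\cdots b_n\vol(L)\big)^{1/n}\le1-S(E)\,E\cdot\gamma,
$$
where the last term is omitted when $E=0$.
\end{lem}
\begin{proof}
Let $s_1,\dots,s_N$ be a basis of $H^0(mL)$ computing $S_m(E)$, and put $j_i=\ord_Es_i$. If $E=0$, take any basis and $j_i=0$. We work on the open set where $X$ and $E$ are smooth, whose complement has codimension at least two.

Logarithmic vector fields do not decrease the order of vanishing along $E$. So taking logarithmic jets of the $s_i$ defines $\cO_X$-linear maps from $\mathcal V=\bigoplus\cO_X(j_iE)$ to the sheaves of logarithmic jets of $\cO_X(mL)$. Their kernels form a finite filtration of $\mathcal V$, whose $l$-th factor embeds in
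$$
\operatorname{Sym}^l\Omega_X(\log E)\otimes\cO_X(mL).
$$
By (B), the slopes of this sheaf are the numbers $m-\sum\alpha_ib_i$ with $\alpha\in\Z_{\ge0}^n$ and $\sum\alpha_i=l$. Comparing degrees gives
$$
\sum j_i\,E\cdot\gamma\le mN-J(N),
$$
where $J(N)$ is the sum of the $N$ smallest values of $\sum\alpha_ib_i$ on $\Z^n_{\ge0}$, counted with multiplicity. Counting lattice points in a simplex shows that $J(N)$ is asymptotic to $\frac n{n+1}N(n!\,N\,b_1\cdots b_n)^{1/n}$. Divide by $mN$ and let $m$ tend to infinity.
\end{proof}

\begin{lem}\label{l-3vol}
Assume $(*)$ with $k=3$ and $\eta\le\frac16$. Then, in the notation of Proposition \ref{p-mmp}, we have $\dim F=3$, $\rddown{B_F}=E$, and
$$
L^3\le L_F^3\le\frac{36}{1-6\tau}.
$$
\end{lem}
\begin{proof}
Since $\tau<\frac16$, we have $\dim F=3$. So $F$ is $\Q$-factorial of Picard number one, and $Z\dashrightarrow F$ is a birational contraction. In particular $L^3\le L_F^3$.

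Put $\Delta=\rddown{B_F}$ and write $K_F+\Delta+(1-\tau')L_F\equiv0$. Then $\tau\le\tau'<\eta$. Let $b_1\ge b_2\ge b_3$ be the slopes of $T_F(-\log\Delta)$, normalised so that $L_F$ has degree $1$. Their sum is $1-\tau'$.

We claim that if $j\in\{1,2\}$, $b_j>b_{j+1}$ and $b_j>0$, then
$$
b_1+\dots+b_j\le1-\frac1{m_j}.
$$
By (C), the HN term of rank $j$ gives an algebraically integrable foliation $\cF$. Take a log resolution $\pi\colon Y\to F$ of $(F,\Delta)$ on which $\cF$ is given by a fibration, with general fibre $Z'$. Let $B'$ be the sum of the horizontal prime divisors which are exceptional or lie over $\Delta$. Then $B'|_{Z'}$ is big, because $\Delta$ is ample. So the restriction of $K_Y+B'+(1-\frac1{m_j})\pi^*L_F$ to $Z'$ is pseudo-effective, by Proposition \ref{p-mmp}. By (D), $K_\cF+\pi_*B'+(1-\frac1{m_j})L_F$ is pseudo-effective. The HN term has first Chern class $-K_\cF-\pi_*B'$, and the claim follows.

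If $b_1>b_2$, the claim gives $b_1\le\frac12$. So $b_2>0$ in all cases. If $b_2>b_3$, the claim gives $b_1+b_2\le\frac56$. Since $\sum b_i<1$, both inequalities also hold when some slopes coincide. Thus $(b_1,b_2,b_3)$ is majorised by $(\frac12,\frac13,\frac16-\tau')$, and in particular $b_3>0$.

If $\Delta$ had two components, there would be a non-constant rational function $h$ with divisor supported on $\Delta$. Then $d\log h$ would give a nonzero map $T_F(-\log\Delta)\to\cO_F$, contradicting $b_3>0$. So $\Delta=E$ and $\tau'=\tau$.

With respect to $L_F$ we have $S(E)=T/4$, and $E$ has degree $1/T$. Lemma \ref{l-jets} now gives $L_F^3\le1/(b_1b_2b_3)\le36/(1-6\tau)$.
\end{proof}

From now on $X$ is as in Theorem \ref{t-4d}. Passing to a small $\Q$-factorialisation, we assume that $X$ is $\Q$-factorial. We write $L$ for $-K_X$ and for its pullbacks. It is semi-ample and big, and $K_Y+L\ge0$ on every resolution $Y$ of $X$.

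\begin{prop}\label{p-pencil}
Let $Y\to X$ be a resolution and let $f\colon Y\to\PP^1$ be a fibration with general fibre $Z$. Put $V=L^3\cdot Z$. Then
$$
L^4\le\max\Big\{56V,\ \frac{72\cdot396^2}{390}\Big\}.
$$
\end{prop}
\begin{proof}
\emph{Step 1.}
We construct a divisor containing a fibre with coefficient more than $2$. Assume $L^4>56V$. Fix $\epsilon>0$ and a rational number $\eta$ with $8V/L^4<\eta<\frac17$.

For each sufficiently divisible $m$, write $f_*\cO_Y(mL)=\bigoplus_{i=1}^N\cO(a_i)$. When $a_i\ge0$, let $s_i\in H^0(mL)$ be a section of the $i$-th summand vanishing only over $0\in\PP^1$. Put
$$
\Theta=\frac\eta{mN}\sum_{a_i\ge0}\Div s_i\sim_\Q\eta'L,\qquad\text{where } 0<\eta'\le\eta.
$$
Then $\Theta\ge a\,f^*0$, where $a=\eta\,(h^0(mL)-N)/(mN)$. As $m$ grows, $a$ tends to $\eta L^4/(4V)>2$.

Take $Z$ very general with respect to these choices and their log resolutions, for all $m$ at once. The $s_i|_Z$ are part of a basis of $H^0(mL|_Z)$. By (E), applied to $L|_Z$, we can fix $m$ so that $a>2$ and
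\begin{equation}\label{e-S}
\ord_E(\Theta|_Z)\le(1+\epsilon)\,\eta\,S(E)\quad\text{for every prime divisor $E$ over $Z$.}
\end{equation}

\emph{Step 2.}
Next we check $(*)$ on the fibre. Replace $Y$ by a log resolution of $\Theta$, and $\Theta$ by its pullback. Let $B$ be the horizontal part of $\Theta\wedge1$.

Suppose that $K_Z+B|_Z+(1-\eta')L|_Z$ is pseudo-effective. By (D), so is $K_Y+2Z+B+(1-\eta')L$. Since $B\le\Theta-af^*0$, so is $K_Y+L-(a-2)Z$. Pushing down to $X$ gives a contradiction. On the other hand, adding $(\Theta-B)|_Z$, which is supported on $\rddown{B|_Z}$, gives the pseudo-effective class $K_Z+L|_Z$. So $(Z,L|_Z,B|_Z,\eta')$ satisfies $(*)$.

\smallskip
\emph{Step 3.}
Finally we compare volumes. Let $F,E,T,\tau$ be as in Proposition \ref{p-mmp}, and put $\beta=\ord_E(\Theta|_Z)$. By Lemma \ref{l-3vol}, $\rddown{B_F}=E$. Hence
$$
K_F+B_F+(1-\eta')L_F\sim_\Q K_F+L_F-(\beta-1)E\sim_\Q(\tau T-\beta)E.
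$$
This is anti-ample, so $\tau T<\beta$. As $Z\dashrightarrow F$ is a birational contraction,
$$
V\,S(E)\le\int_0^T\vol(L_F-xE)\,dx=\frac{T\,L_F^3}4.
$$
Combining these with \eqref{e-S} and Lemma \ref{l-3vol}, we get
$$
\frac{8V}\eta<(1+\epsilon)\frac{2L_F^3}\tau\le(1+\epsilon)\frac{72}{\tau(1-6\tau)}.
$$
We have $\frac1{396}\le\tau<\frac17$, and on this interval $\tau(1-6\tau)\ge390/396^2$. Now let $\epsilon$ tend to $0$ and $\eta$ tend to $8V/L^4$.
\end{proof}

\begin{lem}\label{l-fol}
Let $\cF$ be an algebraically integrable foliation of rank $k\in\{1,2,3\}$ on $X$, and put $N=K_\cF-K_X$. Then $N$ is pseudo-effective. If $L-\lambda N$ is pseudo-effective, then $\lambda\le m_k$. If moreover $k=3$ and $\lambda>7$, then $L^4\le72\cdot396^2/390$.
\end{lem}
\begin{proof}
Take a resolution $\pi\colon Y\to X$ on which the induced foliation $\cF_Y$ is given by a fibration, with general fibre $Z$. Since $K_Z+L|_Z$ is pseudo-effective, so is $K_{\cF_Y}+L$ by (D). Its pushdown is $N$.

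Assume that $L-\lambda N$ is pseudo-effective with $\lambda>1$, and let $\eta\in(\frac1\lambda,1)$ be rational. Then $\eta L-N$ is big. So there is $0\le\Theta\sim_\Q\eta L-N$ on $X$ with a component whose birational transform is vertical. We can assume that $\pi$ is a log resolution of $\Theta$. Let $B$ be the horizontal part of the sum of $\pi_*^{-1}\Theta\wedge1$ and the reduced exceptional divisor.

The pushdown of $K_{\cF_Y}+B+(1-\eta)L$ is $\Q$-linearly equivalent to $\pi_*B-\Theta$, which is nonzero and anti-effective. So $K_Z+B|_Z+(1-\eta)L|_Z$ is not pseudo-effective, by (D).

On the other hand, $K_{\cF_Y}-K_Y$ is trivial on $Z$ and differs from $\pi^*N$ by an exceptional divisor. Thus $(\eta L-B)|_Z$ is $\Q$-linearly equivalent to a divisor supported on $\rddown{B|_Z}$. Therefore $(Z,L|_Z,B|_Z,\eta)$ satisfies $(*)$. Proposition \ref{p-mmp} gives $\eta>1/m_k$, hence $\lambda\le m_k$.

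If $k=3$ and $\lambda>7$, take $\eta=\frac17$. Lemma \ref{l-3vol} gives $L^3\cdot Z\le252$. The base of the fibration is $\PP^1$, because $h^1(\cO_Y)=0$. Since $56\cdot252=14112$, Proposition \ref{p-pencil} gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-4d}]
\emph{Step 1.}
We choose a movable class. For movable $\gamma$ with $L\cdot\gamma=1$, let $b_1\ge\dots\ge b_4$ be the slopes of $T_X$. Their sum is $1$.

If $\gamma$ lies in the interior of the movable cone, then $b_4>0$. Indeed, otherwise the HN term made up of the positive slopes is, by (C), a foliation as in Lemma \ref{l-fol} with $N\cdot\gamma\le0$. As $N$ is pseudo-effective, $N\equiv0$. This contradicts the bound on $\lambda$ in that lemma.

Among the classes with $b_4>0$, choose $\gamma$ maximising $b_1b_2b_3b_4$. To see that it exists, note that the movable classes with $L\cdot\gamma=1$ form a compact set, as $L$ is big. Take a maximising sequence along which the classes and the slopes converge. Each partial sum $b_1+\dots+b_j$ is a supremum of linear functions of $\gamma$, so it is lower semicontinuous. Hence the slopes of the limit class are majorised by the limit of the slopes, and the limit class is a maximiser.

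\smallskip
\emph{Step 2.}
Now we vary $\gamma$. Let $Q_j$ be the HN factors of $T_X$, with slopes $\beta_j$, and let $\gamma'$ be any movable class. With respect to $\gamma+\epsilon\gamma'$, the slopes of $Q_j$ are all $\beta_j+O(\epsilon)$, and their sum changes by $\epsilon\,c_1(Q_j)\cdot\gamma'$. By majorisation, the logarithm of the product of the slopes of $T_X$ changes by at least
$$
\epsilon\sum_j\frac{c_1(Q_j)\cdot\gamma'}{\beta_j}+O(\epsilon^2).
$$
By the choice of $\gamma$, it changes by at most $4\log(1+\epsilon L\cdot\gamma')$. As $\gamma'$ is arbitrary, $4L-\sum c_1(Q_j)/\beta_j$ is pseudo-effective.

Put $x_i=1/b_i$ and $y=4-x_1\ge0$. When $x_k<x_{k+1}$, the HN term $\cF_k$ of rank $k$ is an algebraically integrable foliation by (C), and we put $N_k=K_{\cF_k}-K_X$. Otherwise put $N_k=0$. Summing by parts, we find that
$$
yL-\sum_{k=1}^3(x_{k+1}-x_k)N_k
$$
is pseudo-effective. Each $N_k$ is pseudo-effective, hence so is each $yL-(x_{k+1}-x_k)N_k$. If $y=0$, then all $x_i$ equal $4$. So in all cases Lemma \ref{l-fol} gives
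$$
x_2-x_1\le2y,\qquad x_3-x_2\le6y.
$$
If $x_4-x_3>7y$, the last part of that lemma proves the theorem.

\smallskip
\emph{Step 3.}
We are left with the case $x_4-x_3\le7y$. Then
$$
x_1x_2x_3x_4\le(4-y)(4+y)(4+7y)(4+14y)\le112\,(16-y^2)(y^2+2)\le112\cdot81.
$$
Lemma \ref{l-jets} with $E=0$ gives
$$
L^4\le\Big(\frac54\Big)^4\cdot112\cdot81<22149,
$$
which is less than the bound in the theorem.
\end{proof}

\end{document}
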